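\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Polynomials in two singular moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G15, 11G18, 11G50, 11J68}

\begin{abstract}
Let $F$ be an irreducible polynomial in two variables over $\Qb$, and let $\tau_1,\tau_2$ be CM points with different CM fields. We show that, trivial cases aside, $F(j(\tau_1),j(\tau_2))$ is a unit only finitely often, unless a conjugate of the curve $F=0$ is isogenous to its own complex conjugate. For every $F$, finiteness holds when one of the two discriminants avoids an explicit set of density zero. We also give an asymptotic formula for the norm of $F(\lambda(\tau_1),\lambda(\tau_2))$. The main tool is an improvement of Liouville's inequality for two algebraic points in the plane.
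\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A singular modulus is never a unit \cite{BHK}, and neither is the difference of two singular moduli \cite{Li}. Is anything similar true of their sum, or of an arbitrary polynomial in them? The examples
$$
j(\sqrt{-1})+j(\tfrac{1+\sqrt{-7}}2)+1646=-1,\qquad j(\tfrac{1+\sqrt{-3}}2)\,j(\tau)-1=-1
$$
show that one has to allow finitely many exceptions, and also finitely many horizontal and vertical lines. The same question arises in level $2$. Yang, Yin, and Yu \cite{YYY} proved that $\lambda(\tau)$ and $1-\lambda(\tau)$ are units at infinitely many CM points, and they factored the norm of $\lambda(\tau_1)-\lambda(\tau_2)$ in the manner of Gross and Zagier \cite{GZ}. Those functions are Borcherds products. In this paper we treat arbitrary polynomials, for which no factorization formula is available.

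By a \emph{CM pair} we mean a pair $(x,y)$ of singular moduli whose discriminants $d_1,d_2$, not necessarily fundamental, satisfy $\Q(\sqrt{d_1})\ne\Q(\sqrt{d_2})$. We write $D=\max(|d_1|,|d_2|)$. Throughout, $\Qb\subset\C$, and $F\in\Qb[X,Y]$ is irreducible with
$$
a=\deg_XF\ge1,\qquad b=\deg_YF\ge 1 .
$$
Let $C$ be the curve $F=0$. Let $U(F)$ be the set of CM pairs such that $F(x,y)$ is an algebraic unit and neither $F(x,Y)$ nor $F(X,y)$ is a constant polynomial.

Let $\Phi_N$ be the $N$-th modular polynomial. We call $C$ \emph{modular} if it is given by some $\Phi_N$. We say that $(M,N)$ \emph{links} two curves $C,C'$ if
\begin{equation}\label{eq:link}
\Phi_M(x,x')=\Phi_N(y,y')=0
\end{equation}
for infinitely many $((x,y),(x',y'))\in C\times C'$. Finally, $F$ is \emph{of real type} if $C$ is not modular and some Galois conjugate of $C$ is linked to its own complex conjugate.

\begin{theorem}\label{main}
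Let $F$ be as above.
\begin{enumerate}
\item When $F$ is not of real type, $U(F)$ is finite.
\item For every $F$ there is a set $\EE(F)$ of discriminants, of density zero, such that only finitely many pairs in $U(F)$ have $d_1\notin\EE(F)$ or $d_2\notin\EE(F)$.
\item For every $F$ and $\epsilon>0$, the pairs in $U(F)$ with $D\le T$ lie in $O(T^\epsilon)$ Galois orbits.
\item Let $F'$ be a second such polynomial, with curve $C'$. If no conjugate of $C$ is linked to a conjugate of $C'$, then $U(F)\cap U(F')$ is finite.
\end{enumerate}
\end{theorem}

The set $\EE(F)$ is explicit. Call $d$ \emph{balanced} if it has a divisor between $|d|^{1/2}\exp(-\sqrt{\log|d|})$ and $|d|^{1/2}$. When $F$ is not of real type, put $\EE(F)=\emptyset$. Otherwise let $\mathcal N(F)$ be the set of entries of all the pairs $(M,N)$ which link a conjugate of $C$ to its complex conjugate. It is finite by Lemma \ref{lem:links}. Then
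$$
\EE(F)=\{d:\ d \hbox{ is balanced, or some non-square } N\in\mathcal N(F) \hbox{ is a norm from }\Q(\sqrt d)\}.
$$
For linear polynomials the links are easy to determine.

\begin{corollary}\label{cor:lines}
Let $F=\alpha_1X+\alpha_2Y+\alpha_3$ with $\alpha_i\in\Qb$ and $\alpha_1\alpha_2\neq0$.
\begin{enumerate}
\item Among the CM pairs for which $d_1$ or $d_2$ is not balanced, only finitely many make $F(x,y)$ a unit. In particular this holds among the pairs for which $|d_1|$ or $|d_2|$ is prime.
\item When $\Q(\alpha_1/\alpha_2,\alpha_3/\alpha_2)$ has no real embedding, only finitely many CM pairs make $F(x,y)$ a unit.
\item When $F'$ is of the same form and the two lines are not Galois conjugate, only finitely many CM pairs make both $F(x,y)$ and $F'(x,y)$ units.
\end{enumerate}
\end{corollary}

The proof also gives the size of the norms. Let $h(\alpha)$ be the absolute logarithmic height, and let $\nu(\alpha)=\log|\mathrm N_{\Q(\alpha)/\Q}\alpha|/[\Q(\alpha):\Q]$. Recall that $j=J(\lambda)$ with $J(z)=256(1-z+z^2)^3/(z^2(1-z)^2)$. Let $F^*$ be an irreducible polynomial defining the curve $(J\times J)(C)$.

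\begin{theorem}\label{theo:norm}
Let $(x,y)=(j(\tau_1),j(\tau_2))$ run through CM pairs with $(d_1,d_2)=1$ and $\min(|d_1|,|d_2|)\to\infty$.
\begin{enumerate}
\item When $d_1,d_2$ are not both in $\EE(F)$, one has $\nu(F(x,y))\sim a\,h(x)+b\,h(y)$.
\item When $d_1,d_2$ are not both in $\EE(F^*)$, one has
$$
\nu\big(F(\lambda(\tau_1),\lambda(\tau_2))\big)\sim \frac{a\,h(x)+b\,h(y)}6 .
$$
\end{enumerate}
The right hand sides are $\gg\log D$.
\end{theorem}

These results are cases of the analogue for CM points of Ih's conjecture \cite{BIR}. In one variable, finiteness is due to Habegger \cite{Ha15}. Herrero, Menares, and Rivera-Letelier \cite{HMR} extended it to $S$-units when the zeros are CM points. In two variables, Li \cite{Li} proved that $\Phi_N(x,y)$ is never a unit. We know of no earlier finiteness theorem for CM pairs and a non-modular curve. The closest result is that of Dimitrov and Habegger \cite{DH} for torsion points and atoral polynomials. Our real type corresponds to the toral case, which they leave open.

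We do not settle the real type completely either: Theorem \ref{main} leaves a possible sparse set of exceptions with both discriminants in $\EE(F)$. We do not treat $S$-units or pairs with the same CM field, and our constants are ineffective.

The difficulty is that a single conjugate of $F(x,y)$ could be small enough to cancel all the others in the norm. Liouville's inequality allows exactly this, and linear forms in logarithms do not exclude it when $d_1$ and $d_2$ have comparable size. We use the following inequality instead. For $e=1$ it is Liouville's.

\begin{theorem}\label{theo:liouville}
Let $\xi,\zeta\in\Qb^2$ be points of degrees $m,n$ which are not conjugate over $\Q$. Let $H\ge1$ bound the heights of their coordinates, and let $e\ge1$ be an integer. Assume that no non-zero polynomial in $\Q[X,Y]$ of degree less than $e$ vanishes at $\xi$ or at $\zeta$. Then, with an absolute constant $c$,
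$$
\log\|\xi-\zeta\|\ge-c\,\frac{mnH}{e}.
$$
\end{theorem}

A very small conjugate of $F(x,y)$ gives a root $\beta$ of $F(x,Y)$ very near $y$. We apply Theorem \ref{theo:liouville} to $\xi=(\beta,\bar\beta)$ and $\zeta=(y,\bar y)$. Both points must then lie on a curve of small degree, and this forces an isogeny between each CM curve and its complex conjugate. The idea of comparing a point with its complex conjugate comes from \cite{DH}, where it is combined with root separation on a one-dimensional subtorus.

In Section \ref{sect:norm} we review singular moduli and deduce the main results from two propositions. These are proved in Sections \ref{sect:close} and \ref{sect:deep}. Appendix A contains the proof of Theorem \ref{theo:liouville}, and Appendix B counts CM points near a curve.

\section{The norms of the CM values}\label{sect:norm}

\subsection{Brief review of singular moduli}
Implied constants, and the meaning of ``large'', may depend on the polynomials $F,F'$ and on the small parameters $\epsilon,\eta$. We use the basic properties of heights in \cite[Chapter 1]{BG} freely, including the inequalities of Liouville and Gelfond.

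Let $\FF$ be the closed standard fundamental domain. The singular moduli $y$ of discriminant $d$ form one Galois orbit, of size $|d|^{1/2+o(1)}$ by Siegel's theorem. They are the values $j(\tau)$ at the roots $\tau=(-v+\sqrt d)/2u\in\FF$ of the reduced primitive forms $(u,v,w)$, and $u$ is the minimum of the form. For a given $u$, the congruence $v^2\equiv d\pmod{4u}$ allows $O(|d|^\epsilon g)$ values of $v$, where $g^2$ is the largest square dividing $(4u,d)$. Summing over $g$, one finds that $O(|d|^\epsilon(l+|d|^{1/4}))$ forms have $u$ in a given interval of length $l$, and that $\sum 1/u\ll|d|^\epsilon$. The latter gives the upper bound in
\begin{equation}\label{eq:height}
\log|d|\ll h(y)\ll|d|^\epsilon\qquad(|d|\hbox{ large}).
\end{equation}
The lower bound follows from work of Colmez and Nakkajima--Taguchi, see \cite[Section 2]{Ha15}.

For complex numbers $y,\beta$ put
$$
\rho(y,\beta)=\frac{|y-\beta|}{\max(1,|y|,|\beta|)}.
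$$

\begin{lemma}\label{lem:rho}
There are absolute constants $r_0,c_0>0$ and a finite set $\Sigma\subset\SL_2(\Z)$ with the following properties.
\begin{enumerate}
\item Let $\tau,\omega\in\FF$ with $\rho(j(\tau),j(\omega))\le r\le r_0$. Then $|\gamma\tau-\omega|\ll r^{1/3}$ for some $\gamma\in\Sigma$, and $|\im\tau-\im\omega|\ll r^{1/3}$.
\item Distinct singular moduli with $|d|\le T$ have $\rho\ge T^{-c_0}$. So for large $T$ and any $\beta\in\C$, at most one of them has $\rho(y,\beta)\le T^{-c_0-1}$.
\item For $\beta\in\C$ and $r\le r_0$, the number of $y$ of discriminant $d$ with $\rho(y,\beta)\le r$ is $O(|d|^\epsilon(|d|^{1/2}r^{1/3}+|d|^{1/4}))$, uniformly in $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $j$ has local degree at most $3$, and $1/j$ is a local parameter at the cusp. This gives the first claim of (1). The second follows by symmetry, since a point of $\FF$ has the largest imaginary part in its orbit. For (2), apply Liouville's inequality to the distinct quadratic numbers $\gamma\tau$ and $\omega$, which have height $O(\log T)$. For (3), note that (1) confines $u=\sqrt{|d|}/(2\im\tau)$ to an interval of length $O(|d|^{1/2}r^{1/3})$.
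\end{proof}

\begin{lemma}\label{lem:david}
There is an absolute constant $\kappa\ge1$ such that
$$
\log\rho(y,\beta)\ge-(nH\log|d|)^\kappa
$$
for every singular modulus $y$ of discriminant $d$ and every algebraic $\beta\ne y$ of degree at most $n$ and height at most $H$, where $n,H\ge2$.
\end{lemma}

\begin{proof}
Choose a Weierstrass model over $\Q(\beta)$ with invariant $\beta$ and with $g_2,g_3$ of height $O(H)$. Let $\omega_1,\omega_2$ be a basis of its periods with $\omega=\omega_2/\omega_1\in\FF$. Then $\im\omega\ll nH$. The formula for $g_2^3-27g_3^2$ gives $\log|\omega_1|\le O(nH)$. We apply David's bound for linear forms in elliptic logarithms \cite[Th\'eor\`eme 2.1]{Da} to the two periods. It shows that, with an absolute $c$,
$$
\log|\omega_2-\tau\omega_1|\ge-\big(nH(1+h(\tau))\big)^{c}
$$
for every quadratic $\tau\neq\omega$. Now use Lemma \ref{lem:rho}(1).
\end{proof}

For a CM pair, let $K_i=\Q(\sqrt{d_i})$, let $H_i$ be the ring class field of discriminant $d_i$, and let $h_i=[H_i:K_i]$. The next lemma is well known, see \cite{Ed}.

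\begin{lemma}\label{lem:fields}
One has $[H_1\cap H_2:\Q]\ll D^\epsilon$. When $(d_1,d_2)=1$, one has $H_1\cap H_2=\Q$.
\end{lemma}

\begin{proof}
The image $B$ of $\Gal(\Qb/K_1K_2)$ in $\Gal(H_1\cap H_2/\Q)$ has index at most $4$, and it is a subquotient of the class group of discriminant $d_1$. An automorphism which is trivial on $K_1$ but not on $K_2$ both centralizes and inverts $B$. So $B$ is killed by $2$, and genus theory gives $|B|\ll D^\epsilon$. When $(d_1,d_2)=1$, the field $H_1\cap H_2$ is unramified at every prime.
\end{proof}

\subsection{Close and deep triples}
Let $A(X)$ be the coefficient of $Y^b$ in $F$. A \emph{triple} $(F,x,y)$ consists of $F$ and a CM pair with $|d_1|\le|d_2|=D$ and $A(x)F(x,y)\ne0$. Put
$$
\ell(F,x,y)=\max_{F(x,\beta)=0}\log^+\frac1{\rho(y,\beta)},\qquad \theta=\frac1{400\kappa^2}.
$$
We call the triple \emph{close} if $\ell>D^{1/4}$. We call it \emph{deep} if it is close and $\ell>h_1h_2D^{-\theta/2}$.

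Let $k$ be a Galois number field containing the coefficients of $F$. For a function $f$ on triples, let $\langle f\rangle$ be the average of $f(\sigma F,\sigma x,\sigma y)$ over $\sigma\in\Gal(kH_1H_2/\Q)$. When $f\ge0$, Lemma \ref{lem:fields} gives
\begin{equation}\label{eq:average}
\langle f\rangle\ll\frac{D^\epsilon}{h_1h_2}\sum f(F',x',y').
\end{equation}
The sum is over all triples made of conjugates $F',x',y'$ of $F,x,y$, chosen independently. The factor $D^\epsilon$ can be dropped when $(d_1,d_2)=1$.

Writing $F(x,Y)=A(x)\prod_i(Y-\beta_i)$, we get $\log|F(x,y)|\ge\log|A(x)|+b\log^+|y|-b\ell$. The number $A(x)\ne0$ has bounded denominator and $y$ is integral. So
\begin{equation}\label{eq:lower}
\nu(F(x,y))\ge b\,h(y)-b\langle\ell\rangle-O(1).
\end{equation}

\begin{proposition}\label{prop:shallow}
Let $\eta>0$, and let $(F,x,y)$ be a triple with $D$ large. If none of its conjugates $(\sigma F,\sigma x,\sigma y)$ is deep, then $\langle\ell\rangle\le\eta\log D$.
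\end{proposition}

\begin{proposition}\label{prop:deep}
The following hold for large $D$.
\begin{enumerate}
\item If $(F,x,y)$ is deep, then $F$ is of real type and $d_1,d_2\in\EE(F)$.
\item For a given $F$ there are $O(T^\epsilon)$ deep triples with $T/2<D\le T$.
\item If $(F,x,y)$ and $(F',x',y')$ are deep and have the same discriminants, then $C$ and $C'$ are linked.
\end{enumerate}
\end{proposition}

We assume these two propositions until the end of this section.

\medskip
{\bf Proof of Theorem \ref{main}}: Interchanging the variables preserves $\EE(F)$ and the hypotheses, so it suffices to consider $(x,y)\in U(F)$ with $|d_1|\le|d_2|$. There are finitely many $x$ with $A(x)=0$. For each of them, the non-constant polynomial $F(x,Y)$ takes unit values at only finitely many singular moduli by \cite[Theorem 2]{Ha15}.

Every other pair gives a triple with $\nu(F(x,y))=0$. By \eqref{eq:height} and \eqref{eq:lower} we have $\langle\ell\rangle\gg\log D$ for large $D$. So some conjugate triple is deep by Proposition \ref{prop:shallow}. Conjugate polynomials have the same type and the same set $\EE$. The finiteness and counting claims therefore follow from Proposition \ref{prop:deep}.

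It remains to check that $\EE(F)$ has density zero. For the balanced discriminants this follows from \cite[Theorem 1]{Fo}: the proportion of integers up to $T$ with a divisor in $(z^{1-\delta},z]$, $z=\sqrt T$, tends to $0$ as $T\to\infty$ and $\delta\to0$. Next let $N$ be a non-square which is a norm from $\Q(\sqrt d)$. Then every odd prime $p$ with $(N/p)=-1$ divides $d$ to an even power. Since $\sum 1/p$ diverges over these primes, such $d$ have density zero. \qed

\medskip
{\bf Proof of Corollary \ref{cor:lines}}: The line $Y=X$ is modular, so it is covered by Theorem \ref{main}(1). Suppose that $(M,N)$ links two other lines $Y=\mu(X)$ and $Y=\mu'(X)$. Then $\mu\times\mu'$ maps the curve $\Phi_M=0$ onto the curve $\Phi_N=0$. Comparing the degrees of the first projections, we see that $M=1$ if and only if $N=1$.

For $M>1$, the map $Y_0(M)\to Y(1)$ is branched exactly over $0$ and $1728$, with ramification indices $3$ and $2$ respectively. So $\mu$ would fix $0$ and $1728$ and be the identity. Hence $(M,N)=(1,1)$, and then $\mu=\mu'$. Thus $\mathcal N(F)\subset\{1\}$, the real type requires a real conjugate line, and distinct lines are not linked. Now apply Theorem \ref{main}. \qed

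\medskip
{\bf Proof of Theorem \ref{theo:norm}}: We may assume $|d_1|\le|d_2|$. A modular curve contains no CM pair, and a non-modular $C$ contains finitely many \cite{An}. So $(F,x,y)$ is a triple once $|d_1|$ is large. Put
$$
\Lambda_F(x,y)=a\log^+|x|+b\log^+|y|-\log|F(x,y)|\ \ge-O(1).
$$
For (1) we need $\langle\Lambda_F\rangle=o(h(y))$. Since $F$ is irreducible, $\log|A(x)|+\sum_i\log^+|\beta_i|=a\log^+|x|+O(1)$. Hence
$$
\Lambda_F\le\sum_i\min(\log^+|y|,\log^+|\beta_i|)+b\ell+O(1).
$$
The two propositions give $\langle\ell\rangle=o(\log D)$. For $t>0$, each minimum is at most $t$ unless some $|\beta_i|>e^t$. When $t$ is large, this puts $x$ in a small neighborhood of $\infty$ or of a root of $A$. By equidistribution of CM points \cite{Du,CU}, for a suitable $t$ and large $|d_1|$, at most $\eta h_1$ conjugates of $x$ lie there. By the coprime case of \eqref{eq:average}, the minima have average $O(t+\eta h(y))$. This proves (1).

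For (2), put $\lambda_i=\lambda(\tau_i)$. On $\mathbb P^1\times\mathbb P^1$, the bihomogeneous form of $F$ divides the pull-back of that of $F^*$ under $J\times J$. So
$$
-O(1)\le\Lambda_F(\lambda_1,\lambda_2)\le\Lambda_{F^*}(x,y)+O(1),
$$
and the same holds for all conjugates. Thus $\Lambda_F(\lambda_1,\lambda_2)$ has average $o(h(y))$. Since $256\lambda_i$ is integral, $\log^+|\lambda_i|$ has average $h(\lambda_i)+O(1)=h(j(\tau_i))/6+O(1)$. \qed

\section{Close triples}\label{sect:close}

For a close triple, $\beta$ always denotes a root of $F(x,Y)$ at which $\ell$ is attained.

\begin{lemma}\label{lem:close}
Let $(F,x,y)$ be a close triple with $D$ large. Then
\begin{enumerate}
\item $\min(h_1,h_2)\ge D^{1/(5\kappa)}$ and $|d_1|\ge D^{1/(3\kappa)}$;
\item $C$ is not modular;
\item $\log\max(1,|x|,|y|,|\beta|)\ll(\log D)^\kappa$, and in particular $|y-\beta|\le e^{-\ell/2}$.
\end{enumerate}
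\end{lemma}

\begin{proof}
The number $\beta$ has degree $O(h_1)$ and height $O(D^\epsilon)$. Lemma \ref{lem:david} gives $D^{1/4}\ll(h_1D^{2\epsilon})^\kappa$, and (1) follows. If $C$ were modular, $\beta$ would be a singular modulus of discriminant $O(D)$, against Lemma \ref{lem:rho}(2).

For (3), note that $\max(1,|y|)\asymp\max(1,|\beta|)$. Outside a fixed compact set, $(x,\beta)$ lies on one of finitely many Puiseux branches of $C$ at infinity. There are three kinds. In each case $\alpha\in\Qb$ and $c>0$ depend only on the branch.

{\bf Case 1}: $\beta\to\infty$ and $|x-\alpha|\ll|\beta|^{-c}$. Here $A(\alpha)=0$, so $x\neq\alpha$. Apply Lemma \ref{lem:david} to $x$ and $\alpha$.

{\bf Case 2}: $x\to\infty$ and $|\beta-\alpha|\ll|x|^{-c}$. Then $|y-\alpha|\ll|x|^{-c}+\exp(-D^{1/4})$, and $y\ne\alpha$ for large $D$. Apply Lemma \ref{lem:david} to $y$ and $\alpha$.

{\bf Case 3}: $x\to\infty$ and $|\beta|=|\alpha||x|^r(1+O(|x|^{-c}))$, with $\alpha\ne0$ and $r\in\Q_{>0}$. Near the cusp, $\log|j(\tau)|=2\pi\im\tau+O(1/|j(\tau)|)$. After decreasing $c$ we get
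$$
|\pi\vartheta-\log|\alpha||\ll|x|^{-c}+\exp(-D^{1/4}),\qquad \vartheta=\frac{\sqrt{|d_2|}}{u_2}-r\frac{\sqrt{|d_1|}}{u_1},
$$
where $u_1,u_2$ belong to the reduced forms of $x,y$. Since $K_1\ne K_2$, we have $\vartheta\ne0$. So the left side is non-zero by the Gelfond--Schneider theorem. As $\vartheta$ has degree at most $4$ and height $O(\log D)$, Baker's theorem \cite[Theorem 3.1]{Ba} bounds the left side below by $D^{-O(1)}$. Hence $\log|x|\ll\log D$.
\end{proof}

{\bf Proof of Proposition \ref{prop:shallow}}: We may assume $\eta\le1$. The conjugates with $\ell\le\frac\eta2\log D$ contribute at most $\frac\eta2\log D$ to $\langle\ell\rangle$. We bound the other contributions by \eqref{eq:average}.

By Lemma \ref{lem:rho}(3), there are $O(h_1D^{1/2-\eta/6+\epsilon})$ terms with $\frac\eta2\log D<\ell\le(c_0+1)\log D$. By Lemma \ref{lem:rho}(2), there are $O(h_1)$ terms with $(c_0+1)\log D<\ell\le D^{1/4}$. Finally, there are $O(D^\epsilon)$ close triples by Proposition \ref{prop:count}, applied with $R_1(z)=R_2(z)=z$, $K=K_1K_2$ and $T=D$. Those which are not deep have $\ell\le h_1h_2D^{-\theta/2}$. The three ranges together contribute
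$$
\ll D^{O(\epsilon)}\big(D^{-\eta/6}+D^{-1/4}+D^{-\theta/2}\big),
$$
which tends to $0$ for small $\epsilon$. \qed

\section{Deep triples and isogenies}\label{sect:deep}

\subsection{Finiteness of the links}
On $C$, write locally $x=j(\tau_1)$ and $y=j(\tau_2)$. When $C$ is not modular, the functions $\tau_1,\tau_2$ are algebraically independent over $\C$. This is the Ax--Lindemann theorem for $Y(1)^2$ \cite{Pi}.

\begin{lemma}\label{lem:links}
Only finitely many pairs $(M,N)$ link two given non-modular curves $C,C'$.
\end{lemma}

\begin{proof}
Let $\{\,,\}$ be the Schwarzian derivative, and recall that $\{\tau,j\}$ is a rational function of $j$. So
$$
\Omega=(\{\tau_2,z\}-\{\tau_1,z\})\,dz^2
$$
is a rational quadratic differential on $C$, independent of the local coordinate $z$. It is non-zero because $\tau_2$ is not a M\"obius function of $\tau_1$. Write locally $\Omega=dw^2$. Then $w$ is unique up to $w\mapsto\pm w+\hbox{constant}$, and $I=\{\tau_1,w\}$ is a rational function on $C$.

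If $I$ were constant, $\tau_1$ would be a M\"obius function of $w$ or of some $e^{cw}$, and its monodromy group would be solvable. But that group has finite index in $\operatorname{PSL}_2(\Z)$. So $I$ is not constant.

Define $I'$ on $C'$ in the same way. A link $(M,N)$ gives an irreducible curve $B\subset C\times C'$, dominating both factors, on which \eqref{eq:link} holds. Along $B$, each $\tau_i'$ is a M\"obius function of $\tau_i$, so $I=I'$. Thus $B$ is one of the finitely many components of the curve $I=I'$, and $B$ determines $(M,N)$.
\end{proof}

\subsection{Curves of small degree through conjugate singular moduli}
We write $\|G\|$ for the largest absolute value of a coefficient of $G$. The proof of the next lemma follows the method of \cite{An}.

\begin{lemma}\label{lem:AO}
Let $y,y'$ be singular moduli of the same discriminant $d$, with $|d|$ large. Let $0\neq G\in\Z[X,Y]$ satisfy $G(y,y')=0$, with $\deg G$ and $\log\|G\|$ at most $|d|^{1/(20\kappa)}$. Then $\Phi_N\mid G$ and $\Phi_N(y,y')=0$ for some $N$.
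\end{lemma}

\begin{proof}
Replace $G$ by an irreducible factor in $\Z[X,Y]$ vanishing at $(y,y')$, of degree $g$. We still have $\log\|G\|\ll|d|^{1/(20\kappa)}$. After a Galois conjugation, $y$ belongs to the principal form. Let $(u,v,w)$ be the reduced form of $y'$. Then
$$
|y|\asymp e^{\pi\sqrt{|d|}},\qquad |y'|\ll e^{\pi\sqrt{|d|}/u},\qquad \Phi_u(y,y')=0 .
$$
Suppose that $u\le4g$. The curves $G=0$ and $\Phi_u=0$ share at least $|d|^{1/2-\epsilon}$ conjugates of $(y,y')$, while the product of their degrees is $O(g^3)$. By B\'ezout's theorem, $G=\pm\Phi_u$.

Suppose that $u>4g$. Write $G=\sum_{i\le r}G_i(Y)X^i$ with $G_r\ne0$. The equation $G(y,y')=0$ gives
$$
|G_r(y')|\le(g+1)^2\|G\|\max(1,|y'|)^g/|y|\le e^{-\sqrt{|d|}}.
$$
The roots of $G_r$ have degree at most $g$, so they differ from $y'$, and they have height $O(|d|^{1/(20\kappa)})$. Applying Lemma \ref{lem:david} to each root gives $|G_r(y')|\ge\exp(-|d|^{1/4})$, a contradiction.
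\end{proof}

\subsection{Two deep triples}

\begin{proposition}\label{prop:two}
Let $(F,x,y)$ and $(F',x',y')$ be deep triples with the same discriminants, and let $D$ be large. Then $\Phi_M(x,x')=\Phi_N(y,y')=0$ for some pair $(M,N)$ which links $C$ and $C'$.
\end{proposition}

\begin{proof}
Put $\xi=(\beta,\beta')$, $\zeta=(y,y')$ and $V=h_1h_2D^{-\theta/2}$. By Lemma \ref{lem:close}(3),
\begin{equation}\label{eq:near}
\log\|\xi-\zeta\|\le-V/2
\end{equation}
in the maximum norm. Since $x,x'\in H_1$ and $y,y'\in H_2$, the degrees of $\xi$ and $\zeta$ are $O(h_1)$ and $O(h_2)$. Their coordinates have height at most $H=D^{\theta/4}$. The two points are not conjugate. Otherwise $\beta\neq y$ would be a singular modulus of discriminant $d_2$, against Lemma \ref{lem:rho}(2).

Take $e=\lceil D^\theta\rceil$. Then $h_1h_2H/e=o(V)$. By Theorem \ref{theo:liouville} and \eqref{eq:near}, a non-zero $G\in\Z[X,Y]$ of degree less than $e$ vanishes at one of the two points. By Siegel's lemma \eqref{eq:siegel} we may take $\log\|G\|\ll e^3H$. Passing to a factor, we may assume that $G$ is irreducible in $\Z[X,Y]$ and $\log\|G\|\le D^{4\theta}$.

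At the other point, \eqref{eq:near} and Lemma \ref{lem:close}(3) give $\log|G|\le-V/2+O(D^{4\theta})$. A non-zero value would satisfy $\log|G|\ge-O((h_1+h_2)D^{4\theta})$ by Liouville's inequality. But $(h_1+h_2)D^{4\theta}=o(V)$ by Lemma \ref{lem:close}(1). So $G$ vanishes at both points. By Lemma \ref{lem:AO}, $G=\pm\Phi_N$ for some $N$, and
$$
\Phi_N(y,y')=\Phi_N(\beta,\beta')=0 .
$$

We now transfer this relation to $x$ and $x'$. Enlarge $k$ and rescale so that $F,F'$ have integral coefficients in $k$. Let $\psi=\deg_Y\Phi_N<e$, and consider the resultant
$$
R(X,X')=A(X)^{b'\psi}A'(X')^{b\psi}\prod_{i,l}\Phi_N\big(\beta_i(X),\beta'_l(X')\big),
$$
where $\beta_i(X)$ and $\beta_l'(X')$ are the roots of $F(X,Y)$ and $F'(X',Y)$. It is a polynomial with integral coefficients in $k$, and $R(x,x')=0$. It is non-zero because $\beta_i(X)$ and $\beta'_l(X')$ are algebraically independent. Its norm to $\Z[X,X']$ has degree $O(e)$ and coefficients bounded by $\exp(O(D^{4\theta}))$.

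By Lemma \ref{lem:close}(1), $D^{5\theta}\le|d_1|^{1/(20\kappa)}$. So Lemma \ref{lem:AO} gives an $M$ such that $\Phi_M(x,x')=0$ and $\Phi_M$ divides the norm of $R$. Since $\Phi_M$ is rational and absolutely irreducible, it divides $R$. Hence all but finitely many points of the curve $\Phi_M=0$ lift to points of $C\times C'$ satisfying \eqref{eq:link}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:deep}}
Claim (3) is contained in Proposition \ref{prop:two}. If $(F,x,y)$ is deep, so is its complex conjugate. Hence
\begin{equation}\label{eq:real}
\Phi_M(x,\bar x)=\Phi_N(y,\bar y)=0
\end{equation}
for a pair $(M,N)$ linking $C$ and $\bar C$. By Lemma \ref{lem:close}(2), $F$ is of real type, and $M,N\in\mathcal N(F)$.

We show that $d_2\in\EE(F)$. The argument for $d_1$ is the same, since $\log|d_1|\asymp\log D$. Write $y=j(\mathfrak a)$ with a lattice $\mathfrak a\subset K_2$. By \eqref{eq:real} there is $\mu\in K_2$ such that $\mu\bar{\mathfrak a}\subset\mathfrak a$ has index $N$. Thus $N=\mu\bar\mu$ is a norm from $K_2$, and we are done unless $N=n^2$.

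In that case $\iota(z)=\mu\bar z/n$ is a reflection of $K_2$ with $n\iota(\mathfrak a)\subset\mathfrak a$. Its eigenlines meet $\mathfrak a$ in orthogonal subgroups $\Z z_+$ and $\Z z_-$. Their sum contains $2n\mathfrak a$, so its index $m$ divides $4n^2$. Let $q_\pm$ be the values at $z_\pm$ of the primitive integral quadratic form of $\mathfrak a$. Then
$$
4q_+q_-=m^2|d_2|,\qquad q_\pm\ge u_2\gg|d_2|^{1/2}(\log D)^{-\kappa}
$$
by Lemma \ref{lem:close}(3). So the divisor $(q_+,d_2)$ of $d_2$ is within a factor $O((\log D)^\kappa)$ of $|d_2|^{1/2}$. This divisor or the complementary one shows that $d_2$ is balanced. This proves (1).

For (2), suppose that $\tau\in\FF$ and $\Phi_N(j(\tau),\overline{j(\tau)})=0$. Then $\bar\tau=g\tau$ for an integral matrix $g=\left(\begin{smallmatrix}p&q\\ r&s\end{smallmatrix}\right)$ of determinant $-N$. Taking real and imaginary parts gives
$$
s=-p,\qquad r|\tau|^2-2p\re\tau=q,\qquad |r\tau-p|^2=N .
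$$
Since $\tau\in\FF$, this leaves finitely many $g$ for each $N$. The same is then true for $\tau\in\Sigma\FF$. Put $R_g(z)=z+gz$ if $r\ne0$, and $R_g(z)=z\cdot gz$ if $r=0$. Then $R_g\in\Q(z)$ is non-constant and has no pole in $\HH$. For a quadratic $\tau$ with $\bar\tau=g\tau$, the value $R_g(\tau)$ is rational. By \eqref{eq:real}, claim (2) now follows from Proposition \ref{prop:count} with $K=\Q$, applied to finitely many pairs $(R_1,R_2)$. \qed

\section{Appendix A: A Liouville inequality in the plane}

We use Siegel's lemma in the form given by Bombieri and Vaaler \cite[Section 2.9]{BG}. Suppose that the algebraic numbers $\alpha_1,\dots,\alpha_s$ span a $\Q$-vector space of dimension $r$, with $0<r<s$. Then they satisfy a non-trivial relation $\sum c_i\alpha_i=0$ with $c_i\in\Z$ and
\begin{equation}\label{eq:siegel}
\log\max|c_i|\le\frac r{s-r}\Big(h(\alpha_1:\dots:\alpha_s)+\frac12\log s\Big).
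\end{equation}
We combine it with a lower bound for a Hilbert function. Such bounds are a familiar tool in algebraic approximation, see for example \cite{Ph}. Let $P_L\subset\Q[X,Y]$ be the space of polynomials of degree at most $L$, and let $P_L(\zeta)\subset\Q(\zeta)$ be the space of their values at $\zeta$.

\begin{lemma}\label{lem:hilbert}
Let $\zeta\in\Qb^2$ have degree $n$, and assume that no non-zero element of $P_{e-1}$ vanishes at $\zeta$. Then $\dim P_{2L}(\zeta)\ge\min(n,eL/2)$ for all integers $L\ge e$.
\end{lemma}

\begin{proof}
Let $G_1\neq0$ be a rational polynomial of least degree $t\ge e$ vanishing at $\zeta$. It is irreducible over $\Q$. If it divides every element of $P_L$ vanishing at $\zeta$, then
$$
\dim P_L(\zeta)=\sum_{i=0}^L\min(i+1,t)\ge eL/2 .
$$
Otherwise some $G_2$ coprime to $G_1$, of degree $t'$ with $t\le t'\le L$, vanishes at $\zeta$. Their homogenizations define a finite subscheme $Z\subset\mathbb P^2_\Q$ containing $\zeta$. The Koszul complex shows that $H^1(\mathcal I_Z(s))=0$ for $s\ge t+t'-2$. So the forms of degree $2L$ surject onto $H^0(\mathcal O_Z(2L))$, and $P_{2L}(\zeta)=\Q(\zeta)$.
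\end{proof}

{\bf Proof of Theorem \ref{theo:liouville}}: We may assume $m\le n$ and $\|\xi-\zeta\|\le1$. The hypothesis gives $e(e+1)/2\le m$, so $L=\lceil4m/e\rceil\ge e$. By Lemma \ref{lem:hilbert},
$$
P_{2L}(\xi)=\Q(\xi),\qquad \dim P_{2L}(\zeta)\ge\min(n,2m).
$$
Since $\xi$ and $\zeta$ are not conjugate, $\Q[X,Y]$ surjects onto $E=\Q(\xi)\times\Q(\zeta)$. Let $E_s$ be the image of $P_s$, and put $L'=4L+1$.

We claim that $\dim E_{L'}\ge2m$. This is clear when $n\ge2m$. Otherwise $P_{2L}(\zeta)=\Q(\zeta)$. If $E_{2L+1}\to\Q(\xi)$ were injective, we would have $E_{2L+1}=E_{2L}$. This space would be stable under $X$ and $Y$, hence equal to $E$, which does not inject into $\Q(\xi)$. So $E_{2L+1}$ contains some $(0,w)$ with $w\ne0$. Multiplying by $E_{2L}$ shows that $E_{L'}\supset0\times\Q(\zeta)$. Thus $E_{L'}=E$, and the claim follows.

Choose $2m$ monomials of degree at most $L'$ whose images in $E$ are linearly independent. By \eqref{eq:siegel}, a non-zero integral combination $G$ of them satisfies $G(\xi)=0$ and $\log\|G\|\ll L'H$. Here we used $\log 2m\ll L'$. By the independence, $G(\zeta)\ne0$. So Liouville's inequality gives $\log|G(\zeta)|\ge-O(nL'H)$. On the other hand $\|\zeta\|\le \exp(nH)$, and hence
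$$
\log|G(\zeta)|=\log|G(\zeta)-G(\xi)|\le\log\|\xi-\zeta\|+O(nL'H).
$$
Since $L'\ll m/e$, the theorem follows. \qed

\section{Appendix B: Counting CM points near a curve}

Consider a close triple with $T/2<D\le T$ and $T$ large. Choose $\tau_1,\omega\in\FF$ with $j(\tau_1)=x$ and $j(\omega)=\beta$. By Lemma \ref{lem:rho}(1) we can choose $\tau_2\in\Sigma\FF$ with $j(\tau_2)=y$ and
\begin{equation}\label{eq:tau}
|\tau_2-\omega|\le\exp(-2T^{1/5}).
\end{equation}
The $\tau_i$ are quadratic of height $O(\log T)$.

\begin{proposition}\label{prop:count}
Fix $F$ and non-constant $R_1,R_2\in\Q(z)$ without poles in $\HH$. Let $K$ be a number field of degree at most $4$. The number of close triples $(F,x,y)$ with $T/2<D\le T$ and $R_1(\tau_1),R_2(\tau_2)\in K$ is $O(T^\epsilon)$, uniformly in $K$.
\end{proposition}

The proof is the determinant method of Bombieri and Pila \cite{BP}. Habegger \cite{Ha18} adapted that method to points near a set. We give a direct argument because our points can move into the cusps.

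\begin{proof}
By Lemma \ref{lem:close}, we may assume that $C$ is not modular, and we have $\im\tau_1,\im\omega\ll B$, where $B=(\log T)^\kappa$. By Lemma \ref{lem:rho}(2), each $x$ occurs in at most $b$ of the triples. So we may assume that their points $\tau_1$ are distinct. These points are then at mutual distance at least $T^{-O(1)}$.

{\bf Step 1: charts.} The set of $(\tau,\omega)\in\FF^2$ with $F(j(\tau),j(\omega))=0$ is covered by finitely many holomorphic maps $\phi=(\phi_1,\phi_2)$ to $\HH^2$, of two kinds:
\begin{enumerate}
\item[(i)] $\phi$ is defined for $|t|<20$ and used for $|t|\le1$;
\item[(ii)] $\phi_i(t)=m_it+g_i(e^{2\pi it})$ is defined for $\im t>-20$ and used for $|\re t|\le\frac12$, $\im t\ge0$. Here the $m_i\ge0$ are integers, not both $0$, and the $g_i$ are holomorphic at $0$.
\end{enumerate}
To see this, take a sixth root of a local parameter at each point of the smooth projective model of $C$, and write it as $e^{2\pi it}$ at the points at infinity. Both coordinates then lift to $\HH$. Now rescale, use compactness, and translate by finitely many elements of $\SL_2(\Z)^2$.

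We fix one chart. Our triples have $(\tau_1,\omega)=\phi(t)$ with $\im t\ll B$. Since $\phi_1'$ is bounded, their parameters $t$ are at mutual distance at least $T^{-O(1)}$. Let $t_0$ be one of them. On $|t-t_0|\le10$, the functions $\phi_i$ and $R_i\circ\phi_i$ are bounded by $B^{O(1)}$.

{\bf Step 2: a lower bound.} Let $Q\in\C[z_1,z_2]$ have degree at most $n$ in each variable, with $\|Q\|=1$. We claim that
\begin{equation}\label{eq:sup}
\sup_{|t-t_0|\le1}|Q(\phi(t))|\ge e^{-c_nB}
\end{equation}
for some $c_n\ge1$. For bounded $t_0$ this follows by compactness, since $\phi_1,\phi_2$ are algebraically independent.

In a chart of the second kind, let $W\not\equiv0$ be the Wronskian of the monomials $\phi_1^p\phi_2^q$ with $0\le p,q\le n$. The shift $t\mapsto t+1$ acts unipotently on their span, so $W$ is periodic. It has polynomial growth, so it is a holomorphic function of $e^{2\pi it}$ at $0$. Hence $|W(t_0)|\ge e^{-O(\im t_0)}$ for large $\im t_0$. By Cramer's rule, a derivative of $Q\circ\phi$ of order less than $(n+1)^2$ has absolute value at least $e^{-O(B)}$ at $t_0$. Cauchy's estimate now gives \eqref{eq:sup}.

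{\bf Step 3: determinants.} Cover the parameters by $O(BT^{2\epsilon})$ discs of radius $T^{-\epsilon}$, and fix one disc. Let $s$ be a large integer and $S=s^2$. For $S$ triples in the disc, let $\Delta\in K$ be the determinant whose rows are $(R_1(\tau_1)^pR_2(\tau_2)^q)_{0\le p,q<s}$. Replacing $\tau_2$ by $\omega$ using \eqref{eq:tau}, and expanding in Taylor series, we get
$$
|\Delta|\ll_s B^{O_s(1)}T^{-\epsilon S(S-1)/2}+\exp(-T^{1/5}).
$$
If $\Delta\ne0$, Liouville's inequality gives $|\Delta|\gg_sT^{-csS}$, with $c$ independent of $s$. So for $s$ large in terms of $\epsilon$, all these determinants vanish. The rows therefore satisfy a common linear relation. Clearing the denominators of the $R_i$, we obtain a polynomial $Q$ with $\|Q\|=1$, of degree at most some $n=n(\epsilon)$, which vanishes at all the points $(\tau_1,\tau_2)$ from the disc. By \eqref{eq:tau}, $|Q\circ\phi|\le\exp(-T^{1/5})$ at their parameters.

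{\bf Step 4: interpolation.} Suppose that the disc contains $m=\lceil2c_nB\rceil$ parameters, and let $t_0$ be one of them. Hermite's interpolation formula on the circle $|t-t_0|=10$ gives
$$
\sup_{|t-t_0|\le1}|Q(\phi(t))|\le B^{O(1)}(2/9)^m+T^{O(m)}\exp(-T^{1/5}).
$$
This contradicts \eqref{eq:sup} for large $T$. So there are $O(B^2T^{2\epsilon})$ triples in all, which proves the proposition since $\epsilon$ is arbitrary.
\end{proof}

\end{document}
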